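\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\rrm}{r_{\operatorname{Rm}}}
\newcommand{\rreg}{r_{\operatorname{reg}}}

\title[Minkowski Estimates without Non-Collapsing]{Minkowski Estimates and a Dimension Gap for Ricci Flows without a Non-Collapsing Assumption}
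\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a partial regularity estimate for every closed Ricci flow, in every dimension, with no assumption on curvature, volume or entropy. In a unit $P^\ast$-parabolic ball, the set on which the curvature scale or the injectivity radius is less than $\sigma$ has volume at most $C(n,\epsilon)\sigma^{1-\epsilon}$. The exponent $1$ is optimal. We also prove the analogue for Ricci flow of the Cheeger--Colding dimension gap: under collapse, the parabolic Minkowski dimension drops from $n+2$ to at most $n+1$. As a consequence, we obtain a universal $L^q$ bound on the curvature tensor for all $q<\frac12$.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the study of Hamilton's Ricci flow \cite{Ham} is to describe the small scale geometry of an arbitrary solution. In high dimensions, the best general answer is Bamler's theory \cite{Bam1,Bam2,Bam3}. It shows that if the pointed Nash entropy is at least $-Y$, then the region with curvature scale less than $\sigma$ has spacetime volume at most $C(Y,\epsilon)\sigma^{4-\epsilon}$. In dimension $4$, Fang and Li \cite{FL2} removed the loss in the exponent. For K\"ahler surfaces, Fluck \cite{Flu} gave another proof of their estimate, and showed that at most times the local topology is bounded in terms of $Y$, in analogy with the finiteness theorem of Cheeger and Naber \cite{CN2}.

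All of these estimates assume non-collapsing, and they give no control as $Y\to\infty$. However, a flow on a fixed manifold may collapse as $t\to\infty$, and this is what happens on the thin part in Bamler's description of long time behavior. Limits of collapsing flows exist \cite{Bam2,FL1}, but the structure theory of \cite{Bam3,FL1} does not apply to them. For manifolds with Ricci curvature bounded below, one of the first facts about collapse is the dimension gap of Cheeger and Colding \cite[Theorem 3.1]{CC}: a collapsed limit of $n$-manifolds has Hausdorff dimension at most $n-1$. This was extended to RCD spaces in \cite{DPG}, and the dimension need not be an integer \cite{PW}. The proofs use volume comparison along minimizing geodesics, which is not available on the time slices of a Ricci flow.

In this paper, we prove a Minkowski estimate and a dimension gap for \textit{all} closed Ricci flows. For a spacetime point $x$, we set $\rreg(x)=\min\{\rrm(x),\operatorname{inj}(x)\}$, where $\rrm$ is the curvature scale and $\operatorname{inj}$ is the injectivity radius of the time slice through $x$. The remaining notation is recalled in Section \ref{sec:prelim}.

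\begin{Theorem}[Minkowski Estimate]\label{thm:mink}
Let $n\geq 2$ and $a\in(0,1)$. There exists $C(n,a)<\infty$ such that the following holds. Let $(M^n,(g_t)_{t\in I})$ be a closed Ricci flow with $[-20,0]\subseteq I$, and let $p\in M\times\{0\}$. Then for all $\sigma>0$,
$$|\{x\in P^\ast(p;1)\,\vert\, \rreg(x)<\sigma\}|\leq C(n,a)\,\sigma^{a}.$$
\end{Theorem}

We deduce this from the following bound on the size of the collapsed region.

\begin{Theorem}[Dimension Gap]\label{thm:gap}
In the setting of Theorem \ref{thm:mink}, there exist $Y(n,a),C(n,a)<\infty$ such that the following holds for all $\sigma\in(0,1]$.
\begin{enumerate}
\item The set $\mathcal{C}_\sigma=\{x\in P^\ast(p;1)\,\vert\,\NN_x(\sigma^2)<-Y\}$ is covered by at most $C\sigma^{-(n+2)+a}$ balls $P^\ast(x_i;\sigma)$ with $x_i\in\mathcal{C}_\sigma$.
\item The ball $P^\ast(p;1)$ is covered by at most
$$C\left(e^{\NN_p(1)}\sigma^{-(n+2)}+\sigma^{-(n+2)+a}\right)$$
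$P^\ast$-parabolic balls of radius $\sigma$.
\end{enumerate}
\end{Theorem}

Along a sequence of flows with $\NN_{p_i}(1)\to-\infty$, the first term in (2) disappears. Since $a<1$ is arbitrary, the limiting covering numbers are those of a space of parabolic Minkowski dimension at most $n+1$. In the non-collapsed case, the dimension is $n+2$.

\begin{Corollary}\label{cor:Lp}
In the setting of Theorem \ref{thm:mink}, we have
$$\int_{P^\ast(p;1)}\left(|Rm|^{a/2}+\operatorname{inj}^{-a}\right)dg_t\,dt\leq C(n,a).$$
Moreover, for $\eta\in(0,1)$, we have $\rreg\geq c(n,a)\big(\eta e^{\NN_p(1)}\big)^{1/a}$ on a subset of $P^\ast(p;1)$ of volume at least $(1-\eta)|P^\ast(p;1)|$.
\end{Corollary}

\begin{Remark}
Consider the static flow on the product of a unit flat torus $T^{n-1}$ and a circle of length $\ell\ll1$. Here $\rreg=\ell/2$, and both $|P^\ast(p;1)|$ and $e^{\NN_p(1)}$ are comparable to $\ell$. This shows that Theorems \ref{thm:mink} and \ref{thm:gap}, and both assertions of Corollary \ref{cor:Lp}, fail for $a>1$. We do not prove the endpoint case $a=1$, and we do not claim that our exponent is optimal for $\rrm$ alone. Nor do we bound the topology. For general Ricci flows this is impossible without non-collapsing, as almost flat nilmanifolds show.
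\end{Remark}

The proof is an induction on the number $k$ of Euclidean factors that the flow almost splits. It is a probabilistic form of dimension reduction, in the spirit of \cite{CC,CN1}. Related uniform covering arguments under lower Ricci bounds appear in \cite{SCD}. Instead of covering by balls, we follow a Markov chain which moves backwards in time along the conjugate heat kernel and halves its scale at each step. If $k=n$, an estimate of Krylov \cite{Kry} shows that the flow is non-collapsed. If $k<n$, there are two cases. Where the fibers of the splitting map are small, the entropy gains a full power of the scale. Where they are not, we produce a new splitting direction at scale $s$, outside of a set of probability $O(s)$.

The second case is the main new step. On a manifold with Ricci curvature bounded below, one would use a distance function, which is almost linear away from its cut locus. We use instead the Hopf--Cole transform of a heat flow, a familiar viscous substitute for a distance function (see for instance \cite{BGL}). The key observation is that, when its initial time moves together with its final time, this transform is a \textit{bounded subsolution} of the heat equation. The defect in this equation is exactly the Hessian energy which obstructs splitting (see \eqref{eq:key}). No curvature or entropy bound enters this identity.

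In Section \ref{sec:prelim}, we collect the estimates that we use and discuss splitting maps. In Section \ref{sec:chain}, we introduce the Markov chain. In Section \ref{sec:dichotomy}, we treat the two cases above, and in Section \ref{sec:induction} we carry out the induction. Section \ref{sec:main} contains the proofs of the main theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Throughout, $(M^n,(g_t)_{t\in I})$ is a closed Ricci flow, and $a\in(0,1)$ is fixed. Constants $C,c$ depend only on $n$ and $a$ unless otherwise indicated, and may change from line to line. We denote spacetime points by single letters, and write $t_x$ for the time of $x$. For a subset of $M\times I$, $|\cdot|$ is the volume with respect to $dg_t\,dt$. The curvature scale $\rrm(x)$ is the supremum of those $r$ for which $|Rm|\leq r^{-2}$ on $B_{g_{t_x}}(x,r)\times([t_x-r^2,t_x+r^2]\cap I)$. A \textit{heat flow} is a solution of $\Box u=0$, where $\Box=\partial_t-\Delta_{g_t}$.

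\subsection{Conjugate Heat Kernels}

Let $d\nu_{x;t}=K(x;\cdot,t)\,dg_t=(4\pi\tau)^{-n/2}e^{-f}dg_t$, where $\tau=t_x-t$, be the conjugate heat kernel measure based at $x$. The pointed Nash entropy is $\NN_x(\tau)=\int f\,d\nu_{x;t}-\frac n2$. We set
$$P^\ast(p;A,T^-,T^+)=\big\{x\,\big\vert\, t_x\in[t_p-T^-,t_p+T^+]\cap I,\ d_{W_1}(\nu_{p;t_p-T^-},\nu_{x;t_p-T^-})<A\big\}$$
and $P^\ast(p;r)=P^\ast(p;r,r^2,r^2)$. Recall that $t\mapsto d_{W_1}(\nu_{x;t},\nu_{x';t})$ is non-decreasing, and that $R\geq-\frac{n}{2(t-t')}$ at time $t$ whenever $t'\in I$ and $t'<t$.

We have $\frac{d}{dt}\int F\,d\nu_{x;t}=\int\Box F\,d\nu_{x;t}$ for all smooth $F$. Heat flows $u,u'$ satisfy
\begin{equation}\label{eq:bochner}
\Box\langle\nabla u,\nabla u'\rangle=-2\langle\nabla^2u,\nabla^2u'\rangle,\qquad \Box|\nabla u|\leq0,\qquad |\nabla u|(\cdot,t)\leq\frac{\sup|u(\cdot,t-\tau)|}{\sqrt{2\tau}}.
\end{equation}
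If $F$ is $L$-Lipschitz for $g_t$ and has mean $\bar F$ with respect to $\nu_{x;t}$, where $t=t_x-\tau$, then the log-Sobolev inequality of Hein and Naber \cite{HN} gives
\begin{equation}\label{eq:conc}
\int e^{\lambda(F-\bar F)}\,d\nu_{x;t}\leq e^{\lambda^2L^2\tau}\qquad\text{for all }\lambda\in\mathbb{R}.
\end{equation}
In particular, $F$ has variance at most $2L^2\tau$, and $\nu_{x;t}(F-\bar F>\lambda)\leq e^{-\lambda^2/(4L^2\tau)}$ for $\lambda>0$.

In place of $H_n$-centers, we use the function $\dd_{x;t}(y)=\int d_{g_t}(y,\cdot)\,d\nu_{x;t}$. It is $1$-Lipschitz and satisfies $d_{g_t}(y,y')\leq\dd_{x;t}(y)+\dd_{x;t}(y')$. By the variance bound of \cite[Section 3]{Bam1}, for $t_{x'}\geq t$ we have
\begin{equation}\label{eq:dd}
d_{W_1}(\nu_{x;t},\nu_{x';t})\leq\int\dd_{x;t}\,d\nu_{x';t}\leq d_{W_1}(\nu_{x;t},\nu_{x';t})+C\sqrt{t_x-t}.
\end{equation}

The following estimates do not require a lower entropy bound.

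\begin{Proposition}[Bamler]\label{prop:bam}
Let $p\in M\times I$, $r>0$ and $A,T\geq1$.
\begin{enumerate}
\item The function $\NN_p(\tau)$ is non-positive and non-increasing. If $R\geq-\Lambda$ at time $t'$, where $\Lambda\geq0$, then $F(x)=\NN_x(t_x-t')$ satisfies $\Box F\leq0$ and $|\nabla F|^2\leq\frac{n}{2(t-t')}+\Lambda$ for $t>t'$.
\item If $[t_p-2r^2,t_p]\subseteq I$, then
$$K(p;\cdot,t_p-r^2)\leq Cr^{-n}e^{-\NN_p(r^2)},\qquad |P^\ast(p;r)|\geq c\,e^{\NN_p(r^2)}r^{n+2}.$$
\item Suppose $[t_p-(T+1)r^2,t_p]\subseteq I$, and set $P=P^\ast(p;Ar,Tr^2,Tr^2)$. Each time slice of $P$ has volume at most $C(A,T)e^{\NN_p(r^2)}r^n$. If $x\in P$, $A^{-1}r^2\leq\tau\leq Ar^2$ and $[t_x-2\tau,t_x]\subseteq I$, then $|\NN_x(\tau)-\NN_p(r^2)|\leq C(A,T)$.
\item If $x\in P^\ast(p;r)$, then $P^\ast(x;r')\subseteq P^\ast(p;r+r')$. If $P^\ast(x;r)$ meets $P^\ast(p;r)$, then $P^\ast(x;r)\subseteq P^\ast(p;3r)$. Here all balls are assumed to be defined.
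\end{enumerate}
\end{Proposition}

These are \cite[Propositions 5.2 and 9.4, Corollary 5.11, and Theorems 5.9, 7.1 and 9.8]{Bam1}. The volume bound in (2) follows from the kernel bound. Indeed, by \eqref{eq:dd}, the ball $P^\ast(p;r)$ carries half of the mass of $\nu_{p;t_p-\tau}$ for all $\tau\leq cr^2$.

The next result is used only in the proof of Theorem \ref{thm:mink}. It is a weak form of the $L^q$ curvature bound in \cite[Section 2]{Bam3}.

\begin{Theorem}[Bamler]\label{thm:noncoll}
If $[t_p-2r^2,t_p]\subseteq I$ and $\NN_p(r^2)\geq-Y$, then for all $\sigma>0$,
$$|\{x\in P^\ast(p;r)\,\vert\,\rrm(x)<\sigma\}|\leq C(Y)\sigma^2r^n.$$
\end{Theorem}

\subsection{Splitting Maps}

We call a pair $(p,r)$ \textit{admissible} if $[t_p-8r^2,t_p]\subseteq I$. We use a pointwise variant of the strong splitting maps of \cite{Bam3}.

\begin{Definition}
Let $(p,r)$ be admissible. We say that $p$ is \textit{$(k,\epsilon,r)$-split} if there are heat flows $v=(v_1,\dots,v_k)$ on $M\times[t_p-4r^2,t_p]$ whose gradients are orthonormal at $p$, and which satisfy
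$$\sum_{l}\int_{t_p-4r^2}^{t_p}\int|\nabla^2v_l|^2\,d\nu_{p;t}\,dt<\epsilon.$$
\end{Definition}

This condition is scale invariant, and vacuous for $k=0$. Suppose that $t_p=0$, $r=1$ and $\epsilon\leq1$, and let $v$ be as above. We set
$$\mathcal{E}=\sum_l|\nabla^2v_l|^2+\sum_{l,l'}|\langle\nabla v_l,\nabla v_{l'}\rangle-\delta_{ll'}|,\qquad U(x)=\int_{-4}^{t_x}\int\mathcal{E}\,d\nu_{x;t}\,dt.$$

\begin{Lemma}\label{lem:split}
We have $U(p)\leq C\sqrt\epsilon$. If $-4\leq t<t_x\leq0$ and $\tau=t_x-t$, then $\int U\,d\nu_{x;t}\leq U(x)$, and for all $\lambda>0$,
\begin{align}
\int|v-v(x)|^2\,d\nu_{x;t}&\leq2k\tau+2U(x),\label{eq:second}\\
\nu_{x;t}(|v-v(x)|>\lambda)&\leq Ce^{-c\lambda^2/\tau}+U(x)/\tau.\label{eq:tail}
\end{align}
\end{Lemma}

\begin{proof}
For any heat flow $u$, we have $\int|\nabla u|\,d\nu_{p;t}\geq|\nabla u|(p)$ by \eqref{eq:bochner}. Therefore
$$\int\big(|\nabla u|-|\nabla u|(p)\big)^2d\nu_{p;t}\leq\int|\nabla u|^2d\nu_{p;t}-|\nabla u|^2(p)=2\int_t^0\int|\nabla^2u|^2\,d\nu_{p;t'}\,dt'.$$
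Taking $u=v_l\pm v_{l'}$ gives $U(p)\leq C\sqrt\epsilon$. The second assertion is the reproduction formula for the heat kernel, and \eqref{eq:second} follows from $\Box|v-v(x)|^2=-2\sum_l|\nabla v_l|^2$.

For \eqref{eq:tail}, let $X_\tau$ be the diffusion with generator $\Delta_{g_{t_x-\tau}}$ started at $x$ \cite{ACT}. Its law is $\nu_{x;t_x-\tau}$. Then
\begin{equation}\label{eq:mart}
\xi_\tau=v(X_\tau,t_x-\tau)-v(x)
\end{equation}
is a continuous martingale with covariation $2\langle\nabla v_l,\nabla v_{l'}\rangle\,d\tau$. Outside of an event of probability $U(x)/\tau$, each component has quadratic variation at most $4\tau$. The exponential martingale inequality now gives \eqref{eq:tail}.
\end{proof}

\begin{Lemma}\label{lem:top}
There exist $\epsilon_n>0$ and $Y_0<\infty$, depending only on $n$, such that if $p$ is $(n,\epsilon_n,r)$-split, then $\NN_p(r^2)\geq-Y_0$.
\end{Lemma}

\begin{proof}
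Assume $t_p=0$ and $r=1$. Let $G=(\langle\nabla v_l,\nabla v_{l'}\rangle)$, and let $\xi$ be the martingale \eqref{eq:mart} with $x=p$. Let $\tau_\Lambda$ be the minimum of $2$ and the exit time of $\xi$ from the ball of radius $\Lambda$ in $\mathbb{R}^n$. Krylov's estimate for It\^o processes \cite[Chapter 2, Section 2]{Kry} states that for every Borel set $E\subseteq\mathbb{R}\times\mathbb{R}^n$,
\begin{equation}\label{eq:krylov}
\EE\int_0^{\tau_\Lambda}(\det G)^{\frac1{n+1}}\,\mathbf{1}_E(\tau,\xi_\tau)\,d\tau\leq C(n,\Lambda)|E|^{\frac1{n+1}}.
\end{equation}
By \eqref{eq:second} and Doob's inequality, we may fix $\Lambda(n)$ so that $\PP(\tau_\Lambda<2)\leq\frac14$.

For $\tau\in(1,2)$, let $\Omega_\tau$ be the set of points of $P^\ast(p;A,2,2)$ at time $-\tau$ at which $\|G-\mathrm{Id}\|<\frac12$. By \eqref{eq:dd}, the $\nu_{p;-\tau}$-average of $d_{W_1}(\nu_{p;-2},\nu_{\cdot\,;-2})$ is at most $C$. Hence, for $A(n)$ large and $\epsilon_n$ small, we have $\int_1^2\nu_{p;-\tau}(\Omega_\tau)\,d\tau\geq\frac34$. Take
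$$E=\{(\tau,v(y)-v(p))\,\vert\,\tau\in(1,2),\ y\in\Omega_\tau\}.$$
The left hand side of \eqref{eq:krylov} is then at least $c$. On the other hand, the area formula and Proposition \ref{prop:bam}(3) give $|E|\leq Ce^{\NN_p(1)}$.
\end{proof}

\section{A Markov Chain across Scales}\label{sec:chain}

Let $(p,r_0)$ be admissible, and set $r_j=2^{-j}r_0$ and $z_0=p$. Given $z_j$, choose $\tau$ uniformly in $[r_j^2,2r_j^2]$, independently of the past, and choose $z_{j+1}$ at time $t_{z_j}-\tau$ with law $\nu_{z_j;t_{z_j}-\tau}$. We call $(z_j)$ the \textit{chain started at $(p,r_0)$}. Each pair $(z_j,r_j)$ is admissible, and given $z_0,\dots,z_j$, the remaining sequence is the chain started at $(z_j,r_j)$. Set
$$N_j=\NN_{z_j}(r_j^2),\qquad M_j=(r_j/r_0)^{-a}e^{-N_j}.$$
The ratios $M_{j'}/M_j$ are invariant under parabolic rescaling. Unless otherwise stated, we normalize $t_p=0$ and $r_0=1$.

\begin{Lemma}\label{lem:chain}
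For $j\geq1$, the law of $z_j$ is $h_j(t)\,d\nu_{p;t}\,dt$, where $0\leq h_j\leq1$ and $h_j$ is supported in $[-\frac83,-1]$. For $t$ in this interval and $q\geq1$, we have
\begin{equation}\label{eq:moment}
\int e^{q(N_0-\NN_x(r_j^2))}\,d\nu_{p;t}(x)\leq C(q).
\end{equation}
Consequently, for every event $\mathcal{A}$,
\begin{equation}\label{eq:holder}
\EE[M_j;\mathcal{A}]\leq Cr_j^{-a}\,\PP(\mathcal{A})^{\frac{1+a}2}M_0.
\end{equation}
\end{Lemma}

\begin{proof}
The first assertion follows from the reproduction formula, since the first time step is uniform in $[1,2]$ and $\sum2r_j^2=\frac83$. Let
\begin{equation}\label{eq:F}
F(x)=\NN_x(t_x+4).
\end{equation}
By Proposition \ref{prop:bam}, $F$ is $C$-Lipschitz at each time $t\geq-3$, we have $\NN_x(r_j^2)\geq F(x)$, and $\int F\,d\nu_{p;t}\geq F(p)\geq N_0-C$. Thus \eqref{eq:moment} follows from \eqref{eq:conc}. H\"older's inequality then gives \eqref{eq:holder}.
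\end{proof}

The goal of the next two sections is the following estimate.

\begin{Proposition}\label{prop:main}
There exist $Y_1,C<\infty$, depending only on $n$ and $a$, such that for every admissible pair and every $j\geq0$,
$$\EE[M_j;\,N_j<-Y_1]\leq CM_0.$$
\end{Proposition}

\section{Thin and Thick Points}\label{sec:dichotomy}

Throughout this section, $0\leq k\leq n-1$, and $p$ is $(k,\epsilon,1)$-split by a map $v$. We fix a large integer $i$, and set
$$r=r_i,\qquad\gamma=\frac{1-a}{2n},\qquad\omega=r^{1-\gamma},\qquad\rho=30\,\omega.$$
We always take $r$ so small that $r/\omega$ and $\rho$ are as small as needed. The parameter $\epsilon$ is chosen last. We write $o(1)$ for a quantity which tends to $0$ as $\epsilon\to0$, uniformly over all flows, when the other parameters are fixed.

For a point $z$ with $t_z\in[-\frac83,-1]$, set $t_z^-=t_z-4r^2$. Let $\phi^z$ and $\Phi^z$ be the heat flows whose initial data at time $t_z^-$ are
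$$\min\{\dd_{z;t_z^-},\rho\}\qquad\text{and}\qquad\min\{\dd_{z;t_z^-},\rho\}\cdot\mathbf{1}_{\{|v-v(z)|\leq4\omega\}},$$
respectively. By \eqref{eq:bochner} and \eqref{eq:dd},
\begin{equation}\label{eq:phi}
0\leq\Phi^z\leq\phi^z\leq\rho,\qquad|\nabla\phi^z|\leq1,\qquad\phi^z(z)\leq Cr,\qquad|\nabla\Phi^z|\leq r^{-1}\ \text{ for }t\geq t_z-3r^2.
\end{equation}
Thus $\Phi^z$ is large at points which are far from $z$ but lie close to the same fiber of $v$.

\begin{Definition}
We say that $z$ is \textit{thick} if $\nu_{p;t_z}(\Phi^z\geq0.9\rho)\geq r^{n+4}$, and \textit{thin} otherwise.
\end{Definition}

By \eqref{eq:second} and Chebyshev's inequality, every point $x$ with $t_x\in[t_z^-,t_z]$ and $U(x)\leq r^2$ satisfies
\begin{equation}\label{eq:calm}
\nu_{x;t_z^-}(|v-v(x)|\geq\omega)\leq\tfrac1{20}.
\end{equation}

\begin{Lemma}[Thin Points]\label{lem:thin}
For $r\leq\overline{r}$ and $\epsilon\leq\overline{\epsilon}(r)$, we have
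$$\EE[M_i;\,z_i\text{ is thin}]\leq Cr^{\frac{1-a}2}M_0.$$
\end{Lemma}

\begin{proof}
Fix $t\in[-\frac83,-1]$. Let $\mathcal{G}$ be the set of points at time $t$ with $U\leq r^2$ and $|v-v(p)|\leq r^{-\gamma}$. By Lemma \ref{lem:split}, its complement has $\nu_{p;t}$-measure at most $Ce^{-cr^{-2\gamma}}+o(1)\leq r^4$. Cover the ball of radius $r^{-\gamma}$ about $v(p)$ in $\mathbb{R}^k$ by at most $Cr^{-k}$ sets $Q$ of diameter at most $\omega$.

Suppose that $\mathcal{G}\cap v^{-1}(Q)$ contains a thin point $z$. Let $x\in\mathcal{G}\cap v^{-1}(Q)$ satisfy $\Phi^z(x)<0.9\rho$. This excludes a set of $\nu_{p;t}$-measure less than $r^{n+4}$. By \eqref{eq:calm}, we have $\phi^z(x)\leq\Phi^z(x)+\rho/20<0.95\rho$, and so $\dd_{z;t_z^-}<\rho$ on a set of $\nu_{x;t_z^-}$-measure at least $\frac1{20}$. Since $\dd_{z;t_z^-}$ has variance at most $8r^2$ for this measure, its mean is at most $\rho+Cr<2\rho$. Thus $x\in P^\ast(z;2\rho)$ by \eqref{eq:dd}.

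On this ball, $\NN_x(r^2)\geq\NN_x(\rho^2)\geq\NN_z(\rho^2)-C$. Proposition \ref{prop:bam}(2),(3) therefore gives
$$\int_{P^\ast(z;2\rho)}e^{N_0-\NN_x(r^2)}\,d\nu_{p;t}(x)\leq Ce^{-\NN_z(\rho^2)}\,|P^\ast(z;2\rho)\cap(M\times\{t\})|_{g_t}\leq C\rho^n.$$
We have shown that the thin points at time $t$ lie in the union of $Cr^{-k}$ such balls and a set of measure at most $Cr^4$. On the latter set we use \eqref{eq:moment} with $q=2$. Integrating in $t$, we obtain
$$\EE[M_i;\,z_i\text{ is thin}]\leq Cr^{-a}\big(r^{-k}\rho^n+r^2\big)M_0\leq Cr^{1-a-n\gamma}M_0,$$
because $k\leq n-1$.
\end{proof}

\begin{Lemma}[Thick Points]\label{lem:thick}
Let $m\geq18$ and $\epsilon'>0$. The following holds for $r\leq\overline{r}(m,\epsilon')$ and $\epsilon\leq\overline{\epsilon}(r,m,\epsilon')$. If $s=r_j\in[r^m,r^{18}]$, then
$$\PP\big(z_i\text{ is thick and }z_j\text{ is not }(k+1,\epsilon',s)\text{-split}\big)\leq2r^{-28}s.$$
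\end{Lemma}

\begin{proof}
Write $z=z_i$, $\phi=\phi^z$ and $\Phi=\Phi^z$, and set
$$\kappa=r^{11}/s,\qquad T_\ast=r^{-4}.$$
For $t'\geq t_z-3r^2$, let $Z^{t'}$ be the heat flow which equals $e^{\kappa\Phi}$ at time $t'$, and let $w^{t'}=\kappa^{-1}\log Z^{t'}$. Suppressing the superscript, we have $0\leq w\leq\rho$ and
\begin{equation}\label{eq:w}
\Box w=\kappa|\nabla w|^2,\qquad\Box\big(Z|\nabla w|^2\big)=-2Z|\nabla^2w|^2.
\end{equation}
For a point $x$ with $t_x\in[t_z-\frac83r^2,t_z]$ and for $T\in[0,T_\ast]$, take $t'=t_x-T/\kappa$. This is allowed, since $T_\ast/\kappa=r^{-15}s\leq r^2/3$. Define
$$W_T(x)=w^{t'}(x),\qquad d\hat\nu=e^{\kappa(\Phi-W_T(x))}\,d\nu_{x;t'},\qquad e_T(x)=\int|\nabla\Phi|^2\,d\hat\nu.$$
Note that $\hat\nu$ is a probability measure. Since $\Box e^{\kappa\Phi}=-\kappa^2|\nabla\Phi|^2e^{\kappa\Phi}$, we have $\partial_{t'}w^{t'}(x)=-\kappa e_T(x)$. Together with \eqref{eq:w}, this gives
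\begin{equation}\label{eq:key}
\partial_TW_T=e_T,\qquad\Box W_T=-\kappa D_T,
\end{equation}
where
$$D_T(x)\coloneqq e_T(x)-|\nabla W_T|^2(x)=\frac2{Z(x)}\int_{t'}^{t_x}\int Z|\nabla^2w|^2\,d\nu_{x;t''}\,dt''\geq0.$$
In particular, $|\nabla w|\leq r^{-1}$ by \eqref{eq:phi}. Moreover, $W_T$ is non-decreasing in $T$, and \eqref{eq:conc} applied to $\phi$ gives
\begin{equation}\label{eq:Wupper}
\Phi=W_0\leq W_T\leq\phi+T.
\end{equation}

\begin{Claim}\label{claim:good}
Outside of an event of probability at most $2r^{-28}s$, the point $x=z_j$, with time $t=t_x$, has the following properties:
\begin{enumerate}[label=(\alph*)]
\item $U(x)\leq\epsilon^{1/4}$ and $\mathcal{E}(x)\leq\epsilon^{1/4}$,
\item $|v(x)-v(z)|\leq\omega$, $\phi(x)\leq0.1\rho$, and $\dd_{p;t}(x)\leq r^{-1}$,
\item $\int_0^{T_\ast}D_T(x)\,dT\leq r^{11}$.
\end{enumerate}
\end{Claim}

\begin{proof}
By Lemmas \ref{lem:split} and \ref{lem:chain}, the expectations of $U(x)$, $\mathcal{E}(x)$ and $U(z)$ are at most $C\sqrt\epsilon$. So (a) fails with probability $o(1)$. Given $z$, the law of $x$ is $h(t)\,d\nu_{z;t}\,dt$, where $h\leq r^{-2}$ is supported in $[t_z-\frac83r^2,t_z-r^2]$. By \eqref{eq:tail}, \eqref{eq:conc}, \eqref{eq:dd} and \eqref{eq:phi}, (b) fails with probability at most $Ce^{-cr^{-2\gamma}}+o(1)$. The sum of these two probabilities is less than $r^m\leq s$.

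Since $0\leq W_T\leq\rho\leq1$, integrating the second identity in \eqref{eq:key} gives
$$\int_{t_z-\frac83r^2}^{t_z}\int D_T\,d\nu_{z;t}\,dt\leq\kappa^{-1}.$$
Hence the expectation of $\int_0^{T_\ast}D_T(x)\,dT$ is at most $T_\ast r^{-2}\kappa^{-1}=r^{-17}s$. By Markov's inequality, (c) fails with probability at most $r^{-28}s$.
\end{proof}

From now on, suppose that $z$ is thick and that $x$ satisfies (a)--(c). We will show that $x$ is $(k+1,\epsilon',s)$-split.

\begin{Claim}\label{claim:reach}
We have $W_{T_\ast}(x)\geq0.7\rho$.
\end{Claim}

\begin{proof}
Recall that $\Phi\leq\rho$ is a heat flow. If $\Phi(y)\geq0.9\rho$ at a point $y$ of time $t_z$, it follows that $\nu_{y;t}(\Phi\geq0.8\rho)\geq\frac12$. As $z$ is thick, $\nu_{p;t}(\Phi\geq0.8\rho)\geq\frac12r^{n+4}$. On the other hand, $\nu_{p;t}(\dd_{p;t}>r^{-1})\leq e^{-c/r^2}$. So by (b), there is a point $x'$ at time $t$ with $\Phi(x')\geq0.8\rho$ and $d_{g_t}(x,x')\leq2r^{-1}$.

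Let $\overline W=T_\ast^{-1}\int_0^{T_\ast}W_T\,dT$. On all of $M\times\{t\}$, we have $\Phi\leq\overline W\leq W_{T_\ast}$ and
$$|\nabla\overline W|^2\leq T_\ast^{-1}\int_0^{T_\ast}e_T\,dT=T_\ast^{-1}(W_{T_\ast}-W_0)\leq r^4.$$
Therefore $W_{T_\ast}(x)\geq\overline W(x')-2r\geq0.7\rho$.
\end{proof}

Let $\mathcal{T}=\{T\in[0,T_\ast]\,\vert\,0.3\rho\leq W_T(x)\leq0.6\rho\}$. By (b), \eqref{eq:key}, \eqref{eq:Wupper} and Claim \ref{claim:reach},
\begin{equation}\label{eq:calT}
\mathcal{T}\subseteq[\rho/5,T_\ast],\qquad\int_{\mathcal{T}}e_T(x)\,dT=0.3\rho.
\end{equation}
Let $b_T\in\mathbb{R}^k$ be the vector with components $\langle\nabla W_T,\nabla v_l\rangle(x)$. The next claim shows that the known splitting directions account for only part of the integral in \eqref{eq:calT}.

\begin{Claim}\label{claim:horizontal}
For $T\in\mathcal{T}$, we have $|b_T|\leq4\omega/T$.
\end{Claim}

\begin{proof}
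Let $t'=t-T/\kappa$ and $Z=Z^{t'}$. Since $\Box(Zv_l)=-2\langle\nabla Z,\nabla v_l\rangle$,
$$\int Z\,(v_l-v_l(x))\,d\nu_{x;t'}=2\int_{t'}^t\int\langle\nabla Z,\nabla v_l\rangle\,d\nu_{x;t''}\,dt''.$$
By \eqref{eq:bochner}, we have $\int_{t'}^t\int|\nabla^2Z|^2\,d\nu_{x;t''}\,dt''\leq\sup|\nabla Z|^2\leq C(r,s)$. Using \eqref{eq:bochner} again, with (a) and the Cauchy--Schwarz inequality, the inner integral above equals $\langle\nabla Z,\nabla v_l\rangle(x)+o(1)$. Dividing by $Z(x)\geq1$, we get
\begin{equation}\label{eq:drift}
\int(v-v(x))\,d\hat\nu=2Tb_T+o(1).
\end{equation}

We divide $M\times\{t'\}$ into three parts. Where $|v-v(z)|\leq5\omega$, we have $|v-v(x)|\leq6\omega$ by (b). Where $|v-v(z)|>5\omega$ and $U\leq r^2$, the inequality \eqref{eq:calm} gives $\Phi\leq\rho/20\leq W_T(x)$, and hence $\hat\nu\leq\nu_{x;t'}$. By \eqref{eq:second}, this part contributes at most $Cr$ to $\int|v-v(x)|\,d\hat\nu$. The remaining part has $\nu_{x;t'}$-measure at most $U(x)/r^2=o(1)$, and $\hat\nu\leq e^{\kappa\rho}\nu_{x;t'}$ everywhere. By \eqref{eq:second}, it contributes $o(1)$. Thus $\int|v-v(x)|\,d\hat\nu\leq7\omega$, and the claim follows from \eqref{eq:drift}.
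\end{proof}

Set $q_T=|\nabla W_T|^2(x)-|b_T|^2\leq r^{-2}$. By \eqref{eq:calT}, (c) and Claim \ref{claim:horizontal},
$$\int_{\mathcal{T}}q_T\,dT\geq0.3\rho-r^{11}-\frac{80\omega^2}{\rho}\geq0.2\rho\geq6r.$$
So the set of $T\in\mathcal{T}$ with $q_T\geq r^6$ has measure at least $(6r-r^6T_\ast)r^2\geq5r^3$. By (c), the set on which $D_T(x)>r^8$ has measure at most $r^3$. We may therefore fix $T\in\mathcal{T}$ with
\begin{equation}\label{eq:choice}
q_T\geq r^6,\qquad D_T(x)\leq r^8.
\end{equation}

Let $t'=t-T/\kappa$, $Z=Z^{t'}$ and $w=w^{t'}$. Set $t_1=t-4s^2$, and note that $t_1>t'$ because $T\geq\rho/5$. Let $u$ be the heat flow which agrees with $w$ at time $t_1$. Since $0\leq\Box(w-u)\leq\kappa r^{-2}$, Duhamel's formula and the last estimate in \eqref{eq:bochner} give
\begin{equation}\label{eq:duhamel}
|\nabla u-\nabla w|(x)\leq3\kappa sr^{-2}=3r^9.
\end{equation}
The function $\zeta=Z/Z(x)$ is a probability density with respect to $\nu_{x;t_1}$, and
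$$\int\zeta\log\zeta\,d\nu_{x;t_1}=\int_{t_1}^t\int\zeta\,\kappa^2|\nabla w|^2\,d\nu_{x;t''}\,dt''\leq4s^2\kappa^2r^{-2}=4r^{20}.$$
By Pinsker's inequality, $\int|\zeta-1|\,d\nu_{x;t_1}\leq3r^{10}$. By \eqref{eq:w}, $\int\zeta|\nabla w|^2\,d\nu_{x;t_1}\leq e_T(x)$. Combining these bounds with \eqref{eq:choice} and \eqref{eq:duhamel}, we obtain
\begin{align*}
2\int_{t_1}^t\int|\nabla^2u|^2\,d\nu_{x;t''}\,dt''&=\int|\nabla w|^2\,d\nu_{x;t_1}-|\nabla u|^2(x)\\
&\leq e_T(x)-|\nabla w|^2(x)+Cr^8\leq Cr^8.
\end{align*}

Finally, by (a), the vectors $\nabla v_l(x)$ are orthonormal up to $o(1)$, and the Hessian energy of $v$ with respect to $\nu_x$ is $o(1)$. By \eqref{eq:choice} and \eqref{eq:duhamel}, the distance from $\nabla u(x)$ to their span is at least $r^3/2$, while $|\nabla u|(x)\leq r^{-1}$. Apply the Gram--Schmidt process at $x$ to $v_1,\dots,v_k,u$. This produces $k+1$ heat flows on $M\times[t_1,t]$ with orthonormal gradients at $x$, whose total Hessian energy is at most $Cr^{-6}r^8+o(1)<\epsilon'$.
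\end{proof}

\section{The Induction on the Number of Splittings}\label{sec:induction}

With $Y_0$ as in Lemma \ref{lem:top}, we stop the chain when it becomes non-collapsed. That is, we set
$$\TT=\inf\{j\geq0\,\vert\,N_j\geq-Y_0\},\qquad M_j^\circ=M_j\mathbf{1}_{\{\TT>j\}}.$$

\begin{Proposition}\label{prop:induction}
For each $k\in\{0,\dots,n\}$, there exist $\epsilon_k>0$ and $J_k\in\mathbb{N}$, depending only on $n$ and $a$, such that the following holds. If $p$ is $(k,\epsilon_k,r_0)$-split, then the chain started at $(p,r_0)$ has a stopping time $S$ with $1\leq S\leq J_k$ and $\EE M_S^\circ\leq\frac12M_0$.
\end{Proposition}

We may always take the stopping time in $[1,J_k]$ which minimizes $\EE M^\circ_S$. It is given by backward induction, so it depends measurably on $p$, and such stopping times may be concatenated.

\begin{proof}
For $k=n$, Lemma \ref{lem:top} gives $\TT=0$, and we take $J_n=1$. Suppose that the statement holds for $k+1$, and let $p$ be $(k,\epsilon,1)$-split. Set
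$$m_0=\Big\lceil\frac{58}{1-a}\Big\rceil,\qquad m=m_0(1+2J_{k+1}).$$
Let $i$ be large, and set $r=r_i$ and $j_0=m_0i$. We define $S$ as follows. If $z_i$ is thin, then $S=i$. Otherwise, let $S_0=j_0$. If $l<2j_0$ and $z_{S_l}$ is $(k+1,\epsilon_{k+1},r_{S_l})$-split, we obtain $S_{l+1}$ by running the stopping time of the induction hypothesis from $(z_{S_l},r_{S_l})$. If either condition fails, we set $S=S_l$.

Then $S\leq j_0+2j_0J_{k+1}=mi$. Each completed round at least halves the conditional expectation of $M^\circ$. Let $\mathcal{A}_j$ be the event that $z_i$ is thick and $z_j$ is not $(k+1,\epsilon_{k+1},r_j)$-split. Distinguishing the three ways in which we can stop, we have
$$\EE M_S^\circ\leq\EE[M_i;\,z_i\text{ is thin}]+\sum_{j=j_0}^{mi}\EE[M_j;\mathcal{A}_j]+2^{-2j_0}\,\EE M_{j_0}.$$
We apply Lemma \ref{lem:thin} to the first term, Lemma \ref{lem:thick} and \eqref{eq:holder} to the second, and \eqref{eq:holder} to the third. For $r$ small and $\epsilon\leq\overline\epsilon(r)$, this gives
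$$\frac{\EE M_S^\circ}{M_0}\leq Cr^{\frac{1-a}2}+Cr^{-28}\sum_{j\geq j_0}r_j^{\frac{1-a}2}+C2^{-j_0}\leq Cr^{\frac{1-a}2},$$
by the choice of $m_0$. Since $m$ does not depend on $r$, we may fix $r$ so that the right hand side is at most $\frac12$. We then take $J_k=mi$ and $\epsilon_k=\overline\epsilon(r)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
For $k=0$, Proposition \ref{prop:induction} applies to every admissible pair. Iterating it, we find stopping times $0=S_0<S_1<\cdots$ with $S_{l+1}-S_l\leq J_0$ and $\EE M^\circ_{S_l}\leq2^{-l}M_0$. By \eqref{eq:holder}, the expectation of $\sum_{S_l<j\leq S_{l+1}}M_j\mathbf{1}_{\{\TT\geq j\}}$ is at most $C\,\EE M_{S_l}^\circ$. Hence
\begin{equation}\label{eq:sum}
\sum_{j\geq0}\EE[M_j;\,\TT\geq j]\leq C_1M_0
\end{equation}
for some $C_1(n,a)$. In particular, $\EE[M_j;\TT>j]$ and $\EE[M_\TT;\TT<\infty]$ are both at most $C_1M_0$.

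It remains to control the chains which return to the collapsed region after time $\TT$. Consider a chain with $N_0\geq-Y_0$, and let $F$ be as in \eqref{eq:F}. For $\Lambda$ large, let $S'$ be the first $j\geq1$ for which
$$F(z_j)<F(z_{j-1})-\Lambda r_j^{1/2}.$$
Since $F$ is a $C$-Lipschitz subsolution, \eqref{eq:conc} shows that this inequality has probability at most $e^{-c\Lambda^2/r_j}$. By \eqref{eq:holder}, we may fix $\Lambda(n,a)$ so that
\begin{equation}\label{eq:return}
\EE[M_{S'};\,S'<\infty]\leq\frac{M_0}{2C_1}.
\end{equation}
For $j<S'$, we have $N_j\geq F(z_j)\geq F(p)-3\Lambda\geq-Y_0-C-3\Lambda\eqqcolon-Y_1$.

Fix $J$, and let $V$ be the supremum of $\EE[M_j;N_j<-Y_1]/M_0$ over all flows, all admissible pairs and all $j\leq J$. It is finite by \eqref{eq:holder}. On the event $\{N_j<-Y_1\}$, either $\TT>j$, or the chain restarted at $\TT$ reaches its stopping time $S'$ no later than step $j$. By the Markov property, \eqref{eq:sum} and \eqref{eq:return}, we get
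$$V\leq C_1+C_1\cdot\frac1{2C_1}\cdot V.$$
Thus $V\leq2C_1$, independently of $J$.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:main}

In this section, $[-20,0]\subseteq I$ and $t_p=0$. The chain started at a single point need not see all of a $P^\ast$-parabolic ball, since parts of the ball may have no future. We therefore start chains at all points and all scales.

\begin{Proposition}\label{prop:weighted}
For $\sigma\in(0,1]$, we have
$$\int_{\{x\in P^\ast(p;2)\,\vert\,\NN_x(\sigma^2)<-Y_1\}}e^{-\NN_x(\sigma^2)}\,dg_t\,dt\leq C\sigma^a.$$
\end{Proposition}

\begin{proof}
By the monotonicity of $\NN$, we may assume that $\sigma=r_J$, where $r_j=2^{-j}$. Let $\psi$ be the heat flow with initial data $\dd_{p;-7}$ at time $-7$. It is $1$-Lipschitz, and by \eqref{eq:dd} we have $\psi\leq A$ on $P^\ast(p;2)$ for some $A(n)$. Set
$$\chi=\mathbf{1}_{\{|t|\leq4\}}\min\{1,(A+1-\psi)_+\},\qquad d\mu=\chi\,dg_t\,dt.$$
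Then $\chi=1$ on $P^\ast(p;2)$, and $\{\chi>0\}\subseteq P^\ast(p;A+1,7,7)$. Write $\mathsf{v}=e^{\NN_p(1)}$. By Proposition \ref{prop:bam}(3), the time slices of $\{\chi>0\}$ have volume at most $C\mathsf{v}$, and on this set we have $e^{-\NN_x(r_j^2)}\leq C\mathsf{v}^{-1}$ for all $j$.

Let $\mathcal{K}_j$ be the transition kernel of the chain at scale $r_j$, acting on measures. Consider the defect $\mu_j=(\mu-\mathcal{K}_j\mu)_+\leq\mu$.

\begin{Claim}\label{claim:defect}
The total mass of $\mu_j$ is at most $Cr_j\mathsf{v}$.
\end{Claim}

\begin{proof}
Since $\mathcal{K}_j$ preserves mass, it suffices to bound the mass of $(\mathcal{K}_j\mu-\mu)_+$. The lower bound $R\geq-C$ gives $\int K(\cdot,t+\tau;y,t)\,dg_{t+\tau}\leq1+C\tau$ for $t\geq-7$ and $\tau\leq2$. Write $\chi(x)\leq\chi(y)+(\chi(x)-\chi(y))_+$ in the formula for the density of $\mathcal{K}_j\mu$ at $y$. This bounds the mass in question by
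$$Cr_j^2\mathsf{v}+\int_{\{\chi>0\}}\int(\chi(x)-\chi(y))_+\,\mathcal{K}_j(x,dy)\,dg_t\,dt.$$
The points $x$ with $t_x<-4+2r_j^2$ contribute at most $Cr_j^2\mathsf{v}$. For the others, the inner integral is at most $\int|\psi(y)-\psi(x)|\,\mathcal{K}_j(x,dy)\leq2r_j$, by the variance bound following \eqref{eq:conc}.
\end{proof}

Applying $\mu\leq\mathcal{K}_j\mu+\mu_j$ successively for $j=J-1,\dots,0$, we obtain
$$\mu\leq\mathcal{K}_{J-1}\cdots\mathcal{K}_0\,\mu+\sum_{j=0}^{J-1}\mathcal{K}_{J-1}\cdots\mathcal{K}_{j+1}\,\mu_j.$$
The kernel $\mathcal{K}_{J-1}\cdots\mathcal{K}_{j}$ runs the chain from scale $r_{j}$ to scale $r_J$. Let $H(x)=e^{-\NN_x(r_J^2)}$ where $\NN_x(r_J^2)<-Y_1$, and $H(x)=0$ elsewhere. By Proposition \ref{prop:main}, for a chain started at scale $r_j$ in $\{\chi>0\}$, the expected final value of $H$ is at most $C(r_J/r_j)^a\mathsf{v}^{-1}$. Together with Claim \ref{claim:defect}, this gives
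$$\int H\,d\mu\leq Cr_J^a+C\sum_{j\geq0}r_j\Big(\frac{r_J}{r_j}\Big)^a\leq Cr_J^a,$$
since $a<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $E$ be either $\mathcal{C}_\sigma$ or $P^\ast(p;1)$. Choose a maximal family of disjoint balls $P^\ast(x_i;\sigma/3)$ with $x_i\in E$. By Proposition \ref{prop:bam}(4), they lie in $P^\ast(p;2)$, and the balls $P^\ast(x_i;\sigma)$ cover $E$. By Proposition \ref{prop:bam}(2),(3), we have $|\NN_x(\sigma^2)-\NN_{x_i}(\sigma^2)|\leq C_2$ on $P^\ast(x_i;\sigma/3)$, and
$$\int_{P^\ast(x_i;\sigma/3)}e^{-\NN_x(\sigma^2)}\,dg_t\,dt\geq c\,\sigma^{n+2}.$$
Take $Y=Y_1+C_2$. If $E=\mathcal{C}_\sigma$, these balls lie in the domain of integration in Proposition \ref{prop:weighted}, which proves (1). For (2), we use
$$\int_{P^\ast(p;2)}e^{-\NN_x(\sigma^2)}\,dg_t\,dt\leq e^{Y_1}|P^\ast(p;2)|+C\sigma^a\leq Ce^{\NN_p(1)}+C\sigma^a.\qedhere$$
\end{proof}

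\begin{proof}[Proof of Theorem \ref{thm:mink}]
Since $|P^\ast(p;1)|\leq C$, it suffices to consider small $\sigma$ of the form $2^{-J}$. Each ball of radius $\sigma$ in Theorem \ref{thm:gap} has volume at most $C\sigma^{n+2}$, so $|\mathcal{C}_\sigma|\leq C\sigma^a$.

For $x\in P^\ast(p;1)\setminus\mathcal{C}_\sigma$, let $r\in[\sigma,1]$ be the largest power of $2$ with $\NN_x(r^2)\geq-Y$. If $r<1$, then $x\in\mathcal{C}_{2r}$. So $x$ lies in one of $Cr^{-(n+2)+a}$ balls $P^\ast(x_i;2r)$, and any ball which contains such a point satisfies $\NN_{x_i}(4r^2)\geq-Y-C$. If $r=1$, then $\NN_p(1)\geq-Y-C$, and we use the single ball $P^\ast(p;1)$. Theorem \ref{thm:noncoll} now gives
$$|\{x\in P^\ast(p;1)\setminus\mathcal{C}_\sigma\,\vert\,\rrm(x)<\sigma\}|\leq C\sum_{r\geq\sigma}r^{-(n+2)+a}\,\sigma^2r^n\leq C\sigma^a,$$
where the sum is over powers of $2$.

At every remaining point $x$, we have $\rrm(x)\geq\sigma$ and $\NN_x(\sigma^2)\geq-Y$. By the no local collapsing theorem \cite[Theorem 6.1]{Bam1}, the geodesic ball of radius $\sigma$ about $x$ has volume at least $c\sigma^n$. Hence $\operatorname{inj}(x)\geq c\sigma$ by \cite{CGT}. We conclude that $|\{x\in P^\ast(p;1)\,\vert\,\rreg(x)<c\sigma\}|\leq C\sigma^a$, which proves the theorem.
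\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lp}]
Apply Theorem \ref{thm:mink} with exponent $\frac{1+a}2$, and integrate the distribution function. This gives $\int_{P^\ast(p;1)}\rreg^{-a}\,dg_t\,dt\leq C$, and the first assertion follows since $|Rm|\leq\rreg^{-2}$. The second follows from Theorem \ref{thm:mink} and the bound $|P^\ast(p;1)|\geq c\,e^{\NN_p(1)}$.
\end{proof}

\end{document}
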